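\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qn}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\F}{\mathcal F}

\title{Local Connectivity of Boundaries of Coxeter Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a Coxeter group of finite rank act geometrically on a CAT(0) space. We determine from the Coxeter matrix whether the visual boundary of the space is locally connected. For irreducible non-affine groups the only obstruction is a virtual factor separator. Nothing is assumed about the labels, the dimension of flats, or affine subgroups. In particular, the CAT(0) boundaries of a Coxeter group are either all locally connected or all not.

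As an application, we show that an infinite irreducible non-affine Coxeter group has non-locally connected boundary exactly when it admits a splitting of a specific algebraic form.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The main theorem}
The boundary of a one-ended hyperbolic group is locally connected \cite{BM,Bow,Swa}. For CAT(0) groups this fails, already for $F_2\times\mathbb Z$. Moreover, one group can have several non-homeomorphic visual boundaries \cite{CK}. It is a long-standing problem to decide which CAT(0) groups have locally connected boundary, and whether the answer depends on the space; see \cite{MRT,Dani}. We solve this problem for all Coxeter groups.

Let $(W,S)$ be a Coxeter system with $S$ finite. Its \emph{defining graph} $\Gamma$ has vertex set $S$, and $s\ne t$ are adjacent when the order $m(s,t)$ of $st$ is finite. A subset $T\subset S$ is \emph{spherical} if it generates a finite group. Write $T_\infty$ for the union of the non-spherical irreducible components of $T$, and $T^\perp$ for the set of $s\in S\setminus T$ that commute with every element of $T$.

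\begin{defn}
A subset $T\subset S$ is a \emph{virtual factor} if $(T_\infty)^\perp$ is not spherical. It is a \emph{virtual factor separator} if in addition $\Gamma\setminus T$ has at least two components.
\end{defn}

For right-angled groups this is the notion introduced by Mihalik--Ruane--Tschantz \cite{MRT}. If $W$ is infinite, every spherical subset is a virtual factor. We count the infinite dihedral group as affine.

\begin{thm}\label{main}
Let $(W,S)$ be a Coxeter system of finite rank, and let $W$ act geometrically on a proper CAT(0) space $X$. Then $\partial X$ is locally connected if and only if every irreducible component of $(W,S)$, regarded as a Coxeter system in its own right, satisfies one of the following:
\begin{itemize}
\item[(a)] it is spherical or affine; or
\item[(b)] it has no virtual factor separator.
\end{itemize}
\end{thm}

The proof is quantitative. Fix $o\in X$, identify $\xi\in\partial X$ with the ray from $o$ to $\xi$, and put
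\[
U_t(\xi)=\{\eta\in\partial X: d(\eta(t),\xi(t))\le1\}.
\]
These closed sets form a neighborhood basis at $\xi$.

\begin{thm}\label{quant}
Suppose that $W$ is infinite, irreducible and non-affine, and has no virtual factor separator. There are $C,\alpha>0$ such that for all $\xi\in\partial X$ and $n\ge C$, the set $U_n(\xi)$ lies in a single component of $U_{n^\alpha/C}(\xi)$.
\end{thm}

We record some consequences. The condition in Theorem~\ref{main} does not mention $X$, which gives the first.

\begin{cor}
If one CAT(0) boundary of a Coxeter group is locally connected, then all of them are.
\end{cor}

Second, a one-ended CAT(0) group has connected boundary, and locally connected metric continua are path connected. So every boundary of a one-ended group as in Theorem~\ref{main} is path connected and locally path connected. This applies whenever $W$ is one-ended and all $m(s,t)$ are finite.

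Third, Mihalik--Ruane--Tschantz asked whether the failure of local connectedness can be characterized by splittings. For irreducible Coxeter groups it can; see Theorem~\ref{splitting}.

\begin{exa}
Let $S=P\sqcup Q\sqcup\{a,b\}$, where $P$ and $Q$ have type $\widetilde A_2$ and commute. Let $m(a,b)=\infty$, and let $m(a,s)=m(b,s)=3$ for $s\in P\cup Q$. The only separating set is $P\cup Q$, which is not a virtual factor. So every boundary is locally connected, although $W$ splits over a virtually $\mathbb Z^4$ subgroup. If we change $m(a,s)$ to $\infty$ for all $s\in Q$, then $P$ becomes a virtual factor separator, and no boundary is locally connected.
\end{exa}

\subsection{Related work}
\emph{Right-angled groups.} Mihalik--Ruane \cite{MR} showed that certain amalgams have only non-locally connected boundaries. Mihalik--Ruane--Tschantz \cite{MRT} expressed this obstruction through virtual factor separators, and proved local connectedness for one-ended right-angled groups having neither these nor product separators. They conjectured the classification in the right-angled case. Camp--Mihalik \cite{CM} confirmed it for right-angled groups without $\mathbb Z^3$ subgroups. Theorem~\ref{main} contains that conjecture as a special case.

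\emph{Beyond right angles.} Hruska--Ruane \cite{HR} characterized local connectedness for CAT(0) groups with isolated flats. Cordes--Levcovitz \cite{CL} extended the fans and filters of \cite{MRT} to general Coxeter groups and applied them to Morse boundaries. They observed that the method of \cite{MRT} for visual boundaries does not carry over, and asked for a replacement.

\emph{Fans and progress.} Our starting point is Mu's proof \cite{Mu} of linear connectedness for the boundary of the maximized hyperbolic space of a right-angled Coxeter group. There, fans push a path out of product regions, and leaving product regions repeatedly forces hyperbolic progress. The outward pushes then converge, as in Bestvina--Mess \cite{BM}. We use this scheme inside each irreducible factor of a product region. The new difficulty is that product regions may now separate, so a path cannot always be pushed out of them.

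\subsection{Outline of the proof}
The obstruction is the argument of Mihalik--Ruane, adapted to arbitrary labels.

For the converse, suppose a neighborhood in $\partial X$ splits into two closed parts, and color them differently. Call a vertex of the Cayley graph \emph{mixed} if both colors are visible from it along suitable rays. Fans show that mixed vertices propagate outward. We shall make them propagate so nearly radially that they accumulate inside the neighborhood, which is absurd.

Suppose the letters of a set $A\subset S$ have recurred many times along our sequence of mixed vertices. Then each non-affine factor of $W_A$ contains a bottleneck that geodesics from $o$ must pass (Section~\ref{walls}). Either the sequence can leave the coset of $W_A$, or we can advance in any one factor while keeping the others fixed (Section~\ref{fans}). In the second case, convexity provides relative speeds in the factors for which the motion is almost radial (Section~\ref{slope}).

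We try this at successively larger scales. By the pigeonhole principle the first case occurs only boundedly often. This gives an error that decays like a power of the radius, and hence is summable.

\subsection{Open questions}
\begin{qn}
Can one take $\alpha=1$ in Theorem~\ref{quant}? This would be the visual analogue of the linear connectedness proved in \cite{Mu}.
\end{qn}
\begin{qn}
Is having a virtual factor separator a quasi-isometry invariant of irreducible non-affine Coxeter groups?
\end{qn}

\subsection{Organization}
Section~\ref{background} collects background. Section~\ref{walls} constructs bottlenecks, and Section~\ref{obstruction} uses them to establish the obstruction. Sections~\ref{fans} and~\ref{slope} treat fans and speeds. Section~\ref{proof} proves the main theorems, and Section~\ref{application} gives the application to splittings.

\section{Background}\label{background}

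\subsection{Coxeter groups}
We refer to \cite{Davis} for standard facts. Let $W_T$ be the subgroup generated by $T\subset S$. The conjugates of these subgroups are \emph{parabolic}. The \emph{support} of $w\in W$ is the set of letters in any reduced word for $w$. Note that a subset of a virtual factor is a virtual factor, and that $S$ is not one.

Let $d_S$ be the word metric. Write $u\le v$ if $u$ lies on a geodesic from $1$ to $v$. A letter $s$ is an \emph{ascent} of $u$ if $u<us$, and a \emph{descent} otherwise. The descents of $u$ form a spherical set. If $s,t$ are ascents of $u$ that are adjacent in $\Gamma$, then $u$ is the least vertex of the polygon $uW_{\{s,t\}}$, and the opposite vertex is the greatest.

Each reflection has a \emph{wall}, which divides $W$ into two half-spaces. The distance $d_S(u,v)$ counts the walls separating $u$ from $v$. Two walls \emph{cross} if all four intersections of their half-spaces are nonempty. A \emph{chain} is a sequence of walls bounding strictly nested half-spaces. The \emph{closure} of a set of walls is the smallest parabolic subgroup containing their reflections. A proper inclusion of parabolic subgroups increases the rank.

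The \emph{walls of} a coset $vW_T$ are those with reflection in $vW_Tv^{-1}$. They are exactly the walls separating two of its vertices. Each $u\in W$ has a unique nearest vertex $\pi(u)$ in the coset, its \emph{gate}. The walls separating $u$ from $\pi(u)$ are those separating $u$ from the whole coset.

We use four published results.
\begin{itemize}
\item[(F1)] There is a bound $D$ on the size of a family of pairwise crossing walls \cite{NR}. By Dilworth's theorem, the walls separating two vertices are the union of at most $D$ chains.
\item[(F2)] Only finitely many walls are not separated from $1$ by another wall. There are only finitely many \emph{cone types} $\{w: v\le vw\}$ \cite{BrH}.
\item[(F3)] If $B=B_\infty$, then $W_B$ has normalizer $W_B\times W_{B^\perp}$ and centralizer $W_{B^\perp}$. Its proper parabolic subgroups have infinite index \cite{Deo}; see also \cite[Section~2]{CaM}.
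\item[(F4)] There is $N_0$ with the following property. Let $\mu_0,\dots,\mu_k$ and $\nu_0,\dots,\nu_l$ be chains with $k,l>2N_0$, such that every $\mu_i$ crosses every $\nu_j$. Then either the two chains have the same closure, which is irreducible affine, or the closure of $\mu_{N_0},\dots,\mu_{k-N_0}$ commutes with the closure of $\nu_0,\dots,\nu_l$. This is part of the Grid Lemma \cite[Lemma~2.8]{CaM}, which builds on \cite{Cap}.
\end{itemize}
Put $n_0=2N_0+2$.

\subsection{Actions on CAT(0) spaces}
Fix a geometric action of $W$ on a proper CAT(0) space $(X,d)$, and a point $o\in X$. We identify $w\in W$ with $wo$ and write $|w|=d(o,wo)$. The metrics $d$ and $d_S$ on $W$ are quasi-isometric. Constants implicit in $O(\cdot)$ depend only on $(W,S)$, the action and $o$.

Every geodesic of $X$ is \emph{shadowed} by an edge path in the Cayley graph that follows it at distance $O(1)$. The next lemma is the idea behind the tracking results of \cite{MRT,MT13}.

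\begin{lem}[Betweenness]\label{between}
For each $a$ there is $\kappa(a)$ with the following property. Let $z\in[x,x']$, and let $u,v,u'\in W$ lie within $a$ of $x,z,x'$ respectively. Then at most $\kappa(a)$ walls separate $v$ from both $u$ and $u'$.
\end{lem}
\begin{proof}
Let $r$ be the reflection in such a wall. A path from $u$ to $v$ shadowing $[x,z]$ crosses the wall, so $r$ moves some point of $[x,z]$ a distance bounded in terms of $a$. The same holds for $[z,x']$. Displacement functions are convex, so $r$ moves $z$, and hence $v$, a bounded distance. By properness there are boundedly many possibilities for $v^{-1}rv$.
\end{proof}

In particular, the cosets $vW_T$ are uniformly quasiconvex in $X$.

\begin{lem}[Product structure]\label{product}
Let $B=B_\infty$. Let $(B_1,\dots,B_k)$ be either the pair $(B,B^\perp)$ or, if $B^\perp$ is spherical, the list of irreducible components of $B$. Then $X$ contains a closed convex subspace $Y_1\times\dots\times Y_k$ on which $W_{B_1}\times\dots\times W_{B_k}$ acts factor by factor. If $B_i$ is affine, we may take $Y_i$ to be Euclidean space, with $W_{B_i}$ acting as a cocompact reflection group.
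\end{lem}
\begin{proof}
By (F3), the centralizer of $G=W_{B_1}\times\dots\times W_{B_k}$ is finite. Suppose $G$ fixes a point of $\partial X$. Choose distinct $g_n\in W$ at bounded distance from a ray to that point. For each generator $s$ of $G$, the elements $g_n^{-1}sg_n$ range over a finite set. Hence infinitely many elements $g_ng_m^{-1}$ centralize $G$, a contradiction.

A product of groups acting on a proper CAT(0) space with no fixed point at infinity preserves a closed convex subspace that splits equivariantly \cite[Corollary~10]{Mon}. The last assertion follows from the flat torus theorem for virtually abelian groups \cite[II.7.2]{BH}.
\end{proof}

We fix one such subspace, with a base point, for each of the finitely many choices. In Euclidean factors we place the base point in the interior of the fundamental alcove. For $B=B_\infty$ the lemma gives
\begin{equation}\label{pyth}
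|gh|=\sqrt{|g|^2+|h|^2}+O(1)\qquad(g\in W_B,\ h\in W_{B^\perp}).
\end{equation}
Choose $a$ so that all these base points lie within $a$ of $o$, and every point of $X$ lies within $a$ of a vertex. Put $\kappa=\kappa(a)$.

\section{Walls and bottlenecks}\label{walls}

Until the end of the proof of Theorem~\ref{quant}, we assume that $W$ is infinite, irreducible and non-affine.

\subsection{Ascents and full rays}
The first lemma follows the height of a root, in the manner of the numbers game.

\begin{lem}\label{ascent}
There is $N_1$ with the following property. Let $w\in W_A$, $p\le pw$ and $s\notin A$. If a reduced word for $w$ has more than $N_1$ letters not commuting with $s$, then $s$ is an ascent of $pw$.
\end{lem}
\begin{proof}
Let $w=s_1\cdots s_n$ be that word, put $w_j=s_1\cdots s_j$, and let $\alpha_s$ be the simple root of $s$. Then
\[
w_j\alpha_s=w_{j-1}\alpha_s+2\cos\bigl(\pi/m(s,s_j)\bigr)\,w_{j-1}\alpha_{s_j}.
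\]
Each $w_{j-1}\alpha_{s_j}$ is a positive root, so its coefficients sum to at least $1$. Hence the coefficients of $w\alpha_s$ sum to more than $N_1$. For large $N_1$, (F2) provides a wall $\mu$ separating $p$ from the wall $\nu$ of the edge $(pw,pws)$.

The wall $\nu$ is not a wall of $pW_A$, so $p$ and $pw$ lie on the same side of it. If $s$ were a descent of $pw$, then $\nu$ would separate $p$ from $1$. Then $\mu$ would separate $p$ from both $1$ and $pw$, contradicting $p\le pw$.
\end{proof}

A \emph{ray from $v$} is an edge path $v<vs_1<vs_1s_2<\cdots$. It is \emph{$K$-full} if any $K$ consecutive letters of it include all of $S$.

\begin{lem}\label{full}
There is $K_0$ such that every vertex has a $K_0$-full ray.
\end{lem}
\begin{proof}
Let $J(v)$ be the set of letters that occur in rays from $v$. It is nonempty, and it can only decrease as $v$ increases. Choose $u\ge v$ with $J=J(u)$ minimal. If $J\ne S$, irreducibility gives non-commuting letters $t\in J$ and $s\notin J$. By minimality, some ray from $u$ uses $t$ infinitely often. Lemma~\ref{ascent} shows that $s$ eventually becomes an ascent along it, so $s\in J$, a contradiction.

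Thus $J(v)=S$ for every $v$. Since there are finitely many cone types, each letter can be reached from each vertex in a bounded number of steps. Now reach the letters in cyclic order.
\end{proof}

\subsection{Full chains}
Say that $w$ is \emph{$N$-recurrent with support $A$} if $w=w_1\cdots w_N$, where the lengths add and each $w_j$ has support exactly $A$. We do not bound the lengths of the $w_j$. A chain is \emph{$n$-full for} a parabolic subgroup $P$ if it is a concatenation of $n$ subchains, each with closure $P$.

\begin{lem}\label{chain}
For each $n$ there is $N$ with the following property. If $T$ is irreducible and non-spherical, and $w$ is $N$-recurrent with support $T$, then the walls separating $1$ from $w$ contain an $n$-full chain for $W_T$.
\end{lem}
\begin{proof}
Divide these walls into chains $\mathcal C_1,\dots,\mathcal C_D$ by (F1). For an interval $I\subset\{1,\dots,N\}$, let $P_j(I)$ be the closure of the walls of $\mathcal C_j$ crossed by the pieces $w_i$ with $i\in I$. These groups increase with $I$, and their ranks sum to at most $D|S|$.

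Take $N=m^{D|S|+1}$ with $m$ large. Divide an interval into $m$ equal parts, and pass to a part whenever this lowers the sum of the ranks. We arrive at an interval $I$ with parts $I_1,\dots,I_m$ such that $P_j(I_b)=P_j(I)$ for all $j$ and $b$. Call this group $P_j$. Discard the indices with $P_j$ trivial, and keep one index for each remaining group. These groups generate $W_T$, because the reflections in the walls of any one piece do.

Join $j$ to $j'\ne j$ if $P_j$ and $P_{j'}$ do not commute. We claim the resulting graph is connected. Otherwise $W_T$ is generated by two nontrivial commuting reflection subgroups. Both are normal, and they intersect trivially because $W_T$ has trivial center. Every element of $T$ is conjugate to a reflection in one of them, as one sees in the abelianization, and so lies in one of them. This contradicts the irreducibility of $T$.

Let $j$ and $j'$ be joined. Consider the walls of $\mathcal C_j$ in $n_0$ consecutive parts, and the walls of $\mathcal C_{j'}$ in the next $n_0$ parts. By (F4), some wall of the first family does not cross some wall of the second. Hence the earlier walls of $\mathcal C_j$, followed by the later walls of $\mathcal C_{j'}$, form a chain.

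Now walk through the graph, visiting all its vertices $n$ times in succession. At each vertex $j$, take the walls of $\mathcal C_j$ in one part, and then skip $2n_0$ parts. If $m$ is large enough in terms of $n$, this produces the required chain.
\end{proof}

\begin{lem}\label{few}
Let $P$ be an infinite irreducible parabolic subgroup, and fix an $n_0$-full chain for $P$. Consider the walls that separate two given vertices and cross every wall of the chain. All but $O(1)$ of them have a reflection that either centralizes $P$ or, when $P$ is affine, lies in $P$.
\end{lem}
\begin{proof}
By (F1), any $Dn_0$ exceptional walls contain a chain of $n_0$ walls. This contradicts (F4).
\end{proof}

\subsection{Bottlenecks}
Put $n_1=2n_0D$.

\begin{prop}[Bottlenecks]\label{bottle}
Let $T$ be irreducible and non-spherical, and let $p,u,u'\in W$.
\begin{enumerate}
\item Suppose $T$ is not affine. Suppose there is a $(2n_0+1)$-full chain for $pW_Tp^{-1}$, each of whose walls separates $\{u,p\}$ from $\{u',p'\}$. Then the geodesic $[u,u']\subset X$ passes within $O(d_S(p,p'))$ of $pW_{T^\perp}$.
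\item Suppose $T$ is affine, and let $\pi$ be the gate map to $pW_T$. If $u'\in pW_{T\cup T^\perp}$ and $d_S(\pi(u),\pi(u'))\ge n_1$, then $[u,u']$ passes within $O(1)$ of $\pi(u)W_{T^\perp}$.
\end{enumerate}
\end{prop}
\begin{proof}
Take an edge path from $u$ to $u'$ shadowing $[u,u']$.

(1) Let $z$ be an endpoint of an edge of this path that crosses a wall of the middle subchain. Let $\nu$ be a wall separating $z$ from both $p$ and $p'$. By Lemma~\ref{between}, with $O(1)$ exceptions, $u$ or $u'$ lies on the same side of $\nu$ as $z$.

If $u$ does, then the four vertices $u,z,p,p'$ show that $\nu$ crosses every wall of the first $n_0$ subchains. If $u'$ does, then $\nu$ likewise crosses every wall of the last $n_0$ subchains. By Lemma~\ref{few} and (F3), all but $O(1)$ of the walls $\nu$ are walls of $pW_{T^\perp}$. Every other wall separating $z$ from $p$ separates $p$ from $p'$. So at most $d_S(p,p')+O(1)$ walls separate $z$ from $pW_{T^\perp}$.

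(2) Let $z$ be the first vertex of the path with $d_S(\pi(u),\pi(z))=n_1$. Some chain of $2n_0$ walls of $pW_T$ separates $u$ from $z$. This chain is $n_0$-full, since an irreducible affine group has no proper infinite parabolic subgroup.

Let $\nu$ separate $z$ from $R=pW_{T\cup T^\perp}$. Since $u'\in R$, Lemma~\ref{between} shows that, with $O(1)$ exceptions, $\nu$ also separates $u$ from $R$. It then crosses every wall of the chain. As $\nu$ is not a wall of $R$, Lemma~\ref{few} bounds the number of such walls. So $z$ is within $O(1)$ of $R$, and therefore of $\pi(z)W_{T^\perp}$. This coset is within $n_1$ of $\pi(u)W_{T^\perp}$.
\end{proof}

Let $M\ge2$ be an upper bound for the finite labels $m(s,t)$, and put $K=K_0+M$. Let $\Lambda(v)\subset\partial X$ be the set of accumulation points of all $K$-full rays from $v$. Lemma~\ref{chain} and Proposition~\ref{bottle}(1), applied with $T=S$, give the following.

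\begin{cor}\label{shadow}
If $\eta\in\Lambda(v)$, then the ray from $o$ to $\eta$ passes within $O(1)$ of $v$.
\end{cor}

\section{The obstruction}\label{obstruction}

The strategy of this section is due to Mihalik--Ruane \cite{MR}.

\begin{prop}\label{notlc}
If $(W,S)$ has a virtual factor separator $T$, then $\partial X$ is not locally connected.
\end{prop}
\begin{proof}
Write $W=W_{S_0}*_{W_T}W_{S_1}$, where $S_0\cap S_1=T$, and choose $s_j\in S_j\setminus T$. If $T$ is spherical, then $W$ has infinitely many ends, because it is not affine. The compact space $\partial X$ then has infinitely many components and is not locally connected.

So assume $B=T_\infty$ is nonempty. Let $Z\subset\partial X$ be the limit set of $W_T$, which is also that of $W_B$. The Bass--Serre tree divides $W\setminus W_T$ into two sides, with no edge between them, and $s_j$ lies on side $j$. Any two vertices close enough to a point of $\partial X\setminus Z$ are joined by an edge path missing $W_T$. Indeed, follow their geodesics toward $o$ down to a large fixed radius, where they are close. So the side extends to a locally constant function on $\partial X\setminus Z$.

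Let $\gamma_j$ be a $K$-full ray from $1$ beginning with $s_j$, and let $\eta_j$ be an accumulation point of it. An initial segment of $\gamma_j$ crosses a $(2n_0+2)$-full chain for $W$. For a proper subset $V\subsetneq S$, some wall of the first subchain is not a wall of $W_V$. So all later walls separate $W_V$ from a tail of $\gamma_j$. By Proposition~\ref{bottle}(1), all geodesics from $W_V$ to this tail meet one compact set.

Take $V=T$. Geodesics between two sequences with the same limit in $\partial X$ leave every compact set, so $\eta_j\notin Z$. Thus $\eta_0$ and $\eta_1$ lie in different components of $\partial X\setminus Z$.

Now take $V=B^\perp$, and choose $g\in W_{B^\perp}$ of infinite order, with attracting point $g^+$. The rays from $g^{-n}$ to $\eta_j$ meet one compact set. Hence the rays from $o$ to $g^n\eta_j$ pass within a bounded distance of $g^n$, and $g^n\eta_j\to g^+$. By Lemma~\ref{product} we have $g^+\notin Z$, and clearly $gZ=Z$. So every neighborhood of $g^+$ meets two components of the open set $\partial X\setminus Z$. This is impossible in a locally connected space.
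\end{proof}

\section{Fans}\label{fans}

From now until the end of the proof of Theorem~\ref{quant}, assume also that there is no virtual factor separator. Thus
\[
\Gamma\setminus T\text{ is nonempty and connected for every virtual factor }T.
\]
A \emph{fan} at a vertex, in the sense of \cite{MRT,CL,Mu}, is the sequence of polygons determined by a path of ascents in $\Gamma$. Instead of assembling fans into a filter, we use them to propagate colors.

\subsection{Mixed vertices}
Fix an arbitrary function $c\colon\partial X\to\{0,1\}$. None of our constants depends on $c$. A vertex $v$ is \emph{mixed} if $c$ is not constant on $\Lambda(v)$. Otherwise $v$ is \emph{pure}, and its \emph{color} $f(v)$ is the value of $c$ on $\Lambda(v)$.

If $u\le u'$ and $d_S(u,u')\le M$, then a $K_0$-full ray from $u'$ extends backward to a $K$-full ray from $u$. This has two consequences.

\begin{lem}\label{polygon}
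\leavevmode
\begin{enumerate}
\item If $s,t$ are adjacent ascents of $u$, then all pure vertices of the polygon $uW_{\{s,t\}}$ have the same color.
\item If two pure vertices of different colors lie above $u$, within word distance $2$ of it, then $u$ is mixed.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), use a $K_0$-full ray from the greatest vertex of the polygon. For (2), use $K_0$-full rays from the two vertices.
\end{proof}

Fix $N>\max\{N_1,n_1\}$ large enough that Lemma~\ref{chain} holds with $n=2n_0+1+\kappa$.

\begin{defn}
A \emph{block} is a triple $(p,p',A)$ such that $p\le p'$, the element $p^{-1}p'$ is $N$-recurrent with support $A$, and $p'$ is mixed.
\end{defn}

\subsection{Leaving a virtual factor}

\begin{lem}\label{escape}
\leavevmode
\begin{enumerate}
\item Every mixed vertex $v$ has an ascent $s$ such that $vs$ is mixed.
\item If $(p,p',A)$ is a block and $A$ is a virtual factor, then there is a mixed vertex $u\ge p'$ with $u\notin p'W_A$ and $d_S(p',u)=O(1)$.
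\end{enumerate}
\end{lem}
\begin{proof}
Let $B=B_\infty$ be a virtual factor, let $v$ be mixed, and put
\[
\mathcal V=\{u\in vW_B: u\ge v,\ d_S(u,v)<K\}.
\]
Suppose every letter outside $B\cup B^\perp$ is an ascent of every $u\in\mathcal V$. We claim that $us$ is mixed for some $u\in\mathcal V$ and some ascent $s\notin B$ of $u$.

A letter of $B^\perp$ is a descent either of all vertices of $vW_B$ or of none. So the set $E$ of descents of $u$ outside $B$ does not depend on $u\in\mathcal V$. It is a spherical subset of $B^\perp$, so $B\cup E$ is a virtual factor.

Suppose that all the vertices $us$, with $u\in\mathcal V$ and $s\notin B\cup E$, are pure. Since $\Gamma\setminus(B\cup E)$ is connected, Lemma~\ref{polygon}(1) shows that $f(us)$ does not depend on $s$. Let $u<ut$ be an edge of $\mathcal V$. The set $(B\cup E)\setminus\{t\}$ is a virtual factor, so $t$ is adjacent to some $s\notin B\cup E$. Then $f(us)=f(uts)$. So all these vertices have one color. But every $K$-full ray from $v$ leaves $vW_B$ through one of them. Hence $v$ is pure, a contradiction. This proves the claim.

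Part (1) is the case $B=\varnothing$. For (2), take $B=A_\infty$. By Lemma~\ref{ascent}, the claim applies at every mixed vertex $v\ge p'$ of $p'W_A$. Apply it repeatedly, starting at $p'$. Each application either leaves $p'W_A$ or lengthens the coordinate in the finite factor $W_{A\setminus B}$. The latter happens only boundedly often.
\end{proof}

\subsection{Moving in one factor at a time}
Now let $(p,p',A)$ be a block such that $A$ is not a virtual factor. Let $A_1,\dots,A_k$ be the irreducible components of $B=A_\infty$, and put $\widehat A=B\cup B^\perp\supset A$. Here $B^\perp$ is spherical and $k\ge1$.

\begin{prop}[Steering]\label{steer}
Let $n\ge1$. Suppose that no mixed vertex $u\ge p'$ with $d_S(p',u)\le n+2K$ lies outside $p'W_A$. Then we can construct an edge path $p'=u_0<u_1<\dots<u_n$, one step at a time, so that:
\begin{enumerate}
\item at each step we may prescribe the component $A_i$ containing the next letter;
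\item if that component is affine, we may prescribe the letter to be any ascent in it;
\item each $u_j$ lies below a mixed vertex at word distance at most $K$ from it.
\end{enumerate}
\end{prop}
\begin{proof}
If $\widehat A=S$, then $B=S$ by irreducibility, and Lemma~\ref{escape}(1) suffices. Assume $\widehat A\ne S$, and let $\F=\{u\in p'W_{\widehat A}:u\ge p'\}$. By Lemma~\ref{ascent}, every $s\notin\widehat A$ is an ascent of every $u\in\F$. Call $us$ an \emph{outer neighbor} of $u$. All the outer neighbors considered below are pure, by hypothesis.

By Lemma~\ref{polygon}(1), the color $f(us)$ depends only on $u$ and on the component $\Omega$ of $\Gamma\setminus\widehat A$ containing $s$. Write it as $f(u,\Omega)$. The same lemma gives
\begin{equation}\label{transport}
f(u,\Omega)=f(ut,\Omega)\quad\text{if $t\in\widehat A$ is an ascent of $u$ adjacent to $\Omega$.}
\end{equation}

Let $\F(u)=\{u'\in\F: u'\ge u,\ d_S(u,u')\le K\}$. Call $u$ \emph{split} if both colors occur among the outer neighbors of vertices of $\F(u)$. The vertex $p'$ is split, since it is mixed and every $K$-full ray from it leaves $p'W_{\widehat A}$ within $K$ steps.

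If $u$ is split, then both colors occur at a single vertex or along a single edge of the connected set $\F(u)$. By Lemma~\ref{polygon}(2), $\F(u)$ contains a mixed vertex. It therefore suffices to show that a split vertex $u$ has a split successor of the prescribed kind.

\smallskip
\noindent\textbf{Case 1: $A_i$ is affine.}
For $t\in A_i$ the set $A_i\setminus\{t\}$ is spherical, so $\widehat A\setminus\{t\}$ is a virtual factor. Hence $t$ is adjacent to every component $\Omega$. By \eqref{transport}, $f(u',\Omega)$ does not depend on the $W_{A_i}$-coordinate of $u'$. So $ut$ is split for every ascent $t\in A_i$ of $u$.

\smallskip
\noindent\textbf{Case 2: $A_i$ is not affine.}
Let $Q$ be the nonempty set of ascents of $u$ in $A_i$. The set $A_i\setminus Q$ is spherical, so $\widehat A\setminus Q$ is a virtual factor. Hence $Q\cup(S\setminus\widehat A)$ spans a connected subgraph of $\Gamma$.

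Suppose that $ut$ is split for no $t\in Q$, and let $c_t$ be the color of all outer neighbors of $\F(ut)$. Give $t\in Q$ the color $c_t$, and give $s\notin\widehat A$ the color $f(us)$. Adjacent letters then have equal colors. For $t,t'\in Q$ this is because the greatest vertex of $uW_{\{t,t'\}}$ lies in $\F(ut)\cap\F(ut')$, and the other cases were noted above. So all the $c_t$ equal one color $c_*$.

Let $u'\in\F(u)$. If $u^{-1}u'$ involves a letter of $A_i$, then $u'\in\F(ut)$ for some $t\in Q$, and its outer neighbors have color $c_*$. Otherwise each $t\in Q$ is an ascent of $u'$, and $u't\in\F(ut)$. Every component $\Omega$ is adjacent to some $t\in Q$, so $f(u',\Omega)=f(u't,\Omega)=c_*$. Thus $u$ is not split, a contradiction.
\end{proof}

\section{Choosing the speeds}\label{slope}

We keep the block $(p,p',A)$ and the components $A_1,\dots,A_k$. Proposition~\ref{steer} controls how far we travel in a non-affine factor, but not where. We now show that this is enough to move almost radially.

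\begin{prop}\label{radial}
There is $C_1$ with the following property. Suppose that $A$ is not a virtual factor, that $d_S(p,p')\le\ell$, and that $L\ge C_1\ell$. Put $\lambda=\sqrt{\ell L}$. Then one of the following holds.
\begin{enumerate}
\item There is a mixed vertex $u\ge p'$ outside $p'W_A$ with $d_S(p',u)=O(L)$.
\item There is a mixed vertex $q$ with
\[
d(p',q)=L+O(\lambda)\qquad\text{and}\qquad d(o,q)\ge d(o,p')+L-O(\lambda).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $Y_1\times\dots\times Y_k$ be the subspace of Lemma~\ref{product} for $A_1,\dots,A_k$, with base point $(y_1,\dots,y_k)$. Write vertices of $p'W_B$ as $p'h_1\cdots h_k$ with $h_i\in W_{A_i}$. If $A_i$ is affine, let $p'g_i$ be the gate of $1$ in $p'W_{A_i}$. Otherwise put $g_i=1$.

\smallskip
\noindent\textbf{Step 1: bottlenecks.}
Call $x=p'h_1\cdots h_k$ \emph{advanced in factor $i$} in the following cases.
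\begin{itemize}
\item $A_i$ is affine and $p'h_i\ge p'$.
\item $A_i$ is not affine, and all but at most $\kappa$ of the walls of $p'W_{A_i}$ that separate $1$ from $p'$ also separate $1$ from $x$.
\end{itemize}
This condition depends only on $h_i$. We claim that
\begin{equation}\label{pass}
\text{if $x$ is advanced in factor $i$, then $[o,x]$ passes within $O(\ell)$ of $p'g_iW_{A_i^\perp}$.}
\end{equation}
For affine $A_i$ this is Proposition~\ref{bottle}(2), since $N>n_1$. Otherwise, the $W_{A_i}$-coordinate of $p^{-1}p'$ is $N$-recurrent with support $A_i$. So a $(2n_0+1+\kappa)$-full chain for $pW_{A_i}p^{-1}$ separates $p$ from $p'$. Its first $2n_0+1$ subchains separate $1$ from $x$. Apply Proposition~\ref{bottle}(1), and note that $pW_{A_i^\perp}$ is within Hausdorff distance $O(\ell)$ of $p'W_{A_i^\perp}$.

\smallskip
\noindent\textbf{Step 2: a flat box.}
We choose unit speed geodesics $\sigma_i$ in $Y_i$, with $\sigma_i(0)=y_i$ and defined at least on $[0,2L]$. We also choose $h_i(t)\in W_{A_i}$ with $h_i(t)y_i$ within $O(1)$ of $\sigma_i(t)$, such that $p'h_i(t)$ is advanced in factor $i$ for $t\ge0$.

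If $A_i$ is not affine, choose a long $e_i\in W_{A_i}$ with $p'e_i\ge p'$, and let $\sigma_i$ run from $y_i$ to $e_iy_i$. The point of $p'(Y_1\times\dots\times Y_k)$ with coordinates $\sigma_i(t)$ and $y_j$ for $j\ne i$ is within $a$ of some vertex. Let $p'h_i(t)$ be the gate of that vertex in $p'W_{A_i}$. Lemma~\ref{between} gives both required properties.

If $A_i$ is affine, let $\sigma_i$ be the straight ray that starts at $g_iy_i$ and passes through $y_i$ at time $0$. A straight ray crosses each reflecting hyperplane at most once. So for $t\ge0$ the point $\sigma_i(t)$ lies in a closed alcove $h_i(t)$ with $p'h_i(t)\ge p'$.

In both cases $\sigma_i$ starts at $g_iy_i$. The map
\[
\beta(t_1,\dots,t_k)=p'\bigl(\sigma_1(t_1),\dots,\sigma_k(t_k)\bigr)
\]
embeds a Euclidean box isometrically in $X$. Hence $\varphi(\mathbf t)=d(o,\beta(\mathbf t))$ is convex.

\smallskip
\noindent\textbf{Step 3: a direction of slope almost one.}
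Let $\mathbf t^0=(\lambda,\dots,\lambda)$ and $x=\beta(\mathbf t^0)$. The point $x$ is within $O(1)$ of a vertex that is advanced in every factor. By \eqref{pass}, for each $i$ there is $z_i\in[o,x]$ within $O(\ell)$ of $p'g_iW_{A_i^\perp}$. Let $z=z_j$ be the one nearest to $x$.

For each $i$ we have $z\in[z_i,x]$. By quasiconvexity, $z$ is within $O(\ell)$ of $R_i=p'W_{A_i\cup A_i^\perp}$. Let $\bar z$ be a vertex within $a$ of $z$. A wall separating $\bar z$ from $p'W_B$ either separates $\bar z$ from some $R_i$, or is a wall of $p'W_{A_i^\perp}$ for every $i$. In the second case it is one of the boundedly many walls of $p'W_{B^\perp}$. So $z$ is within $O(\ell)$ of a vertex $p'b_1\cdots b_k$ with $b_i\in W_{A_i}$.

Apply Lemma~\ref{product} to the pair $(A_i,A_i^\perp)$. The segment $[z_i,x]$ is within $O(\ell)$ of a geodesic in the translate by $p'$ of that product, and geodesics in a product project to geodesics in each factor. It follows that $b_i$ is within $O(\ell)$ of the segment $[g_i,h_i(\lambda)]\subset X$. By convexity of the metric, $b_iy_i$ is within $O(\ell)$ of the part of $\sigma_i$ between $g_iy_i$ and $\sigma_i(\lambda)$. Moreover, $b_j$ is within $O(\ell)$ of $g_j$, because $z=z_j$.

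Thus $z$ is within $O(\ell)$ of a point $\beta(\mathbf t^1)$ with $t^1_i\le\lambda$ for all $i$ and $t^1_j\le0$. In particular $\|\mathbf t^0-\mathbf t^1\|\ge\lambda$. Since $z\in[o,x]$,
\[
\varphi(\mathbf t^0)-\varphi(\mathbf t^1)\ge\|\mathbf t^0-\mathbf t^1\|-O(\ell).
\]
Let $\mathbf e$ be the unit vector in the direction of $\mathbf t^0-\mathbf t^1$. Its entries are nonnegative. Put $\mathbf t^*=\mathbf t^0+L\mathbf e\in[0,2L]^k$. Then $\|\mathbf t^*\|=L+O(\lambda)$, and convexity gives
\begin{equation}\label{gain}
\varphi(\mathbf t^*)\ge\varphi(\mathbf t^0)+L\bigl(1-O(\ell/\lambda)\bigr)\ge d(o,p')+L-O(\lambda).
\end{equation}

\smallskip
\noindent\textbf{Step 4: steering.}
Take $n$ to be a sufficiently large fixed multiple of $L$. If the hypothesis of Proposition~\ref{steer} fails for $n$, then (1) holds. Otherwise, advance in the factors one after another. In an affine factor, follow a reduced word for $h_i(t_i^*)$. In a non-affine factor, advance until the coordinate $h_i$ first satisfies $|h_i|\ge t_i^*$. We reach a vertex $q'=p'h_1\cdots h_k\ge p'$ within $O(1)$ of a mixed vertex $q$. It satisfies $|h_i|=t_i^*+O(1)$ for all $i$, so $d(p',q')=L+O(\lambda)$.

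For each non-affine factor in turn, replace $h_i$ by $h_i(t_i^*)$. Just before this replacement, the current vertex is advanced in factor $i$. By \eqref{pass}, the geodesic from $o$ to it passes within $O(\ell)$ of a vertex $p'h$ with $h\in W_{A_i^\perp}$. By \eqref{pyth}, the replacement changes the distance to $p'h$ by $O(1)$. So it increases the distance to $o$ by at most $O(\ell)$.

After all the replacements we are within $O(1)$ of $\beta(\mathbf t^*)$. Hence $d(o,q')\ge\varphi(\mathbf t^*)-O(\ell)$, and \eqref{gain} gives (2).
\end{proof}

\section{Local connectedness of the boundary}\label{proof}

We first eliminate alternative (1) of Proposition~\ref{radial} by working at several scales. Put $J=(N+1)^{|S|}$.

\begin{prop}\label{move}
There is $\rho_0$ such that for every $\rho\ge\rho_0$ and every mixed vertex $v$, there is a mixed vertex $q$ with
\[
1\le d(v,q)\le\rho^{2J+2}\qquad\text{and}\qquad d(o,q)\ge d(o,v)+\bigl(1-O(\rho^{-1/2})\bigr)\,d(v,q).
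\]
\end{prop}
\begin{proof}
Put $\ell_j=(C_2\rho)^j$ for a large constant $C_2$. We construct mixed vertices $v=v_0<v_1<\cdots$ with $d_S(v_0,v_j)\le\ell_j$.

Given $v_j$, consider the sets $A$ such that $(v_i,v_j,A)$ is a block for some $i<j$. If there are none, choose $v_{j+1}$ by Lemma~\ref{escape}(1). Otherwise these sets are nested, and we let $A$ be the largest.

If $A$ is a virtual factor, Lemma~\ref{escape}(2) gives $v_{j+1}\notin v_jW_A$. If it is not, apply Proposition~\ref{radial} with $\ell=\ell_j$ and $L=\rho\ell_j$. Under alternative (1) we again obtain $v_{j+1}\notin v_jW_A$. Under alternative (2) we stop. In that case $\ell_j\le\lambda=L\rho^{-1/2}$, so $v_j$ may be replaced by $v$ in both estimates. The vertex $q$ is then as required, provided $j\le J$ and $\rho_0$ is large.

Suppose the construction runs for $J$ steps without stopping. Define the support of an interval of steps to be the set of letters used in it. Divide the $J$ steps into $N+1$ equal intervals. If one of these has smaller support than the whole, pass to it and repeat. Supports are nonempty, so we pass to a smaller interval at most $|S|-1$ times. We thus find $N+1$ consecutive intervals with the same support $A'$.

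Let $v_i$ and $v_j$ be the initial vertices of the first and last of these intervals. Then $(v_i,v_j,A')$ is a block, and $v_{j+1}\in v_jW_{A'}$. This contradicts the choice of $v_{j+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{quant}]
Put $\alpha=1/(8J+8)$ and $R=n^\alpha/C$, where $C$ is a large constant and $n\ge C$. For $x\in X\cup\partial X$ outside the open $R$-ball about $o$, let $x(R)$ be the point at distance $R$ from $o$ on the geodesic to $x$.

Let $\xi_0=\xi$ and $\xi_1\in U_n(\xi)$. By convexity, $d(\xi_0(R),\xi_1(R))\le R/n<1/4$. Suppose that $\xi_0$ and $\xi_1$ lie in different components of the compact set $U_R(\xi)$. Then $U_R(\xi)$ is a disjoint union of closed sets $Z_0\ni\xi_0$ and $Z_1\ni\xi_1$. Let $c$ be the indicator function of $Z_1$. It is locally constant on the open set
\[
U=\{\eta\in\partial X: d(\eta(R),\xi(R))<1\}.
\]

\smallskip
\noindent\textbf{The first mixed vertex.}
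For each vertex $v$, choose an accumulation point $\eta_v$ of a $K_0$-full ray from $v$. Take a bi-infinite edge path shadowing the union of $\xi_0[n,\infty)$, $[\xi_0(n),\xi_1(n)]$ and $\xi_1[n,\infty)$. By Corollary~\ref{shadow}, $\eta_v\to\xi_j$ as $v\to\xi_j$ along this path. So the path has an edge $v<vs$ with $c(\eta_v)\ne c(\eta_{vs})$.

Both of these points lie in $\Lambda(v)$, so $q_0=v$ is mixed. It satisfies $d(o,q_0)\ge n-O(1)$ and $d(q_0(R),\xi(R))=O(R/n)$.

\smallskip
\noindent\textbf{Pushing outward.}
Given $q_m$, put $r_m=d(o,q_m)$, and obtain $q_{m+1}$ from Proposition~\ref{move} with $\rho=r_m^{1/(2J+2)}$. Writing $L_m=d(q_m,q_{m+1})$, we have
\[
1\le L_m\le r_m,\qquad r_{m+1}-r_m\ge(1-\varepsilon_m)L_m,\qquad \varepsilon_m=O(r_m^{-2\alpha})\le\tfrac12.
\]
In particular $r_m\to\infty$ and $r_{m+1}\le2r_m$. Let $\theta_m$ be the comparison angle at $o$ between $q_m$ and $q_{m+1}$. By the law of cosines,
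\[
4r_mr_{m+1}\sin^2(\theta_m/2)=L_m^2-(r_{m+1}-r_m)^2\le2\varepsilon_mL_m^2.
\]
Hence $\theta_m=O\bigl((r_{m+1}-r_m)\,r_m^{-1-\alpha}\bigr)$. Comparison with an integral gives $\sum_m\theta_m=O(n^{-\alpha})$.

The CAT(0) inequality gives $d(q_m(R),q_{m+1}(R))\le R\theta_m$. Therefore, for large $C$,
\[
d(q_m(R),\xi(R))=O(Rn^{-\alpha})\le\tfrac12\qquad\text{for all }m.
\]
So a subsequence of $(q_m)$ converges to a point $\eta\in U$. By Corollary~\ref{shadow}, the corresponding sets $\Lambda(q_m)$ also converge to $\eta$. But $c$ takes both values on each of them, and it is constant near $\eta$. This contradiction proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose first that $W$ is infinite, irreducible and non-affine. If there is a virtual factor separator, apply Proposition~\ref{notlc}. If there is none, Theorem~\ref{quant} shows that every point of $\partial X$ has arbitrarily small connected neighborhoods. So $\partial X$ is locally connected.

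Now let $W$ be arbitrary. The boundary is empty if $W$ is finite. Otherwise apply Lemma~\ref{product} to the irreducible components $B_1,\dots,B_k$ of $S_\infty$. The group $W_{S_\infty}$ has finite index in $W$, so it acts cocompactly on $X$. Hence each $W_{B_i}$ acts geometrically on $Y_i$, and $\partial X$ is the join $\partial Y_1*\dots*\partial Y_k$.

This join is a quotient of $\prod_i\partial Y_i\times\Delta^{k-1}$, and it contains the product of $\prod_i\partial Y_i$ with the open simplex as an open subset. So it is locally connected if and only if each $\partial Y_i$ is. If $B_i$ is affine, then $\partial Y_i$ is a sphere. The other factors are covered by the first paragraph.
\end{proof}

\section{Application to group splittings}\label{application}

We finish by restating the criterion without reference to a generating set. The link is the visual decomposition theorem of Mihalik--Tschantz \cite{MT09}. It implies that if $W$ splits nontrivially as an amalgam over $H$, then some $T\subset S$ separates $\Gamma$ and has $W_T$ conjugate into $H$.

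\begin{thm}\label{splitting}
Let $(W,S)$ be an infinite, irreducible, non-affine Coxeter system of finite rank. The following are equivalent:
\begin{enumerate}
\item $W$ splits nontrivially as an amalgam over a subgroup $H$, and some element $g$ of infinite order, with $\langle g\rangle\cap H=1$, centralizes a finite index subgroup of $H$;
\item $(W,S)$ has a virtual factor separator;
\item some CAT(0) boundary of $W$ is not locally connected;
\item no CAT(0) boundary of $W$ is locally connected.
\end{enumerate}
\end{thm}
\begin{proof}
Conditions (2), (3) and (4) are equivalent by Theorem~\ref{main}, since $W$ acts geometrically on its CAT(0) Davis complex. If $T$ is a virtual factor separator, then (1) holds with $H=W_T$ and any element $g\in W_{(T_\infty)^\perp}$ of infinite order.

Assume (1). After conjugating, there is a separating set $T$ with $W_T\le H$. Put $B=T_\infty$. Then $g$ centralizes a finite index subgroup of $W_B$. By (F3), the smallest parabolic subgroup containing this subgroup is $W_B$ itself. So $g$ normalizes $W_B$, and $g\in W_B\times W_{B^\perp}$. If $B^\perp$ were spherical, a nontrivial power of $g$ would lie in $W_B\le H$. Hence $T$ is a virtual factor separator.
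\end{proof}

\end{document}
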